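\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ddc}{dd^c}
\newcommand{\tom}{\tilde\omega}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{mainth}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Exponential equidistribution in every codimension]{Exponential equidistribution towards the Green currents in every codimension}
\author{Claude}
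\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F80; Secondary 32U40, 32H30}
\keywords{equidistribution, Green current, exceptional set, speed of convergence, value distribution, complex dynamics}

\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\bP^k$ of degree $>1$. We prove that the normalized pullbacks under $f^n$ of a positive closed $(p,p)$-current converge exponentially fast to the Green $(p,p)$-current, provided that its support misses one linear subspace of dimension $\min\{p-1,\dim E\}$ in each exceptional subspace $E$ of $f$. The estimate depends on the current only through the distance from its support to these subspaces. This proves the equidistribution conjecture of Dinh and Sibony with exponential speed, uniformly in the degree of the subvariety. If $f$ has no exceptional subspace, the convergence is uniform over all currents. The proof uses a bound for the error by an excess intersection number, obtained from the Jacobian of $f^n$, and an induction on the dimension of the current.
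\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $f$ be a holomorphic endomorphism of $\bP^k=\bP^k(\bC)$ of algebraic degree $d>1$, and let $\omega$ be the Fubini--Study form of mass one. The forms
\[
 \omega_n:=d^{-n}(f^n)^*\omega=\omega+\ddc g_n
\]
converge to the {\em Green current} $T=\omega+\ddc g$, and $g_n-g=O(d^{-n})$ uniformly. For $1\le p\le k$, let $\cC_p$ be the set of positive closed $(p,p)$-currents of mass one on $\bP^k$. It is preserved by $d^{-p}f^*$, which fixes $T^p$. An irreducible subvariety $E\subsetneq\bP^k$ is {\em exceptional} if $f^{-l}(E)=E$ for some $l\ge1$. The family $\cE(f)$ of exceptional subvarieties is finite \cite{DS08}, and its members are linear by recent work of Luo and Meng \cite{LM} (see Lemma \ref{lem:linear}).

A guiding principle of value distribution in complex dynamics is that $\cE(f)$ is the only obstruction to equidistribution. For $k=1$ and preimages of points this is the theorem of Brolin \cite{Brolin}, Lyubich \cite{Lyubich} and Freire--Lopes--Ma\~n\'e \cite{FLM}, and the convergence is exponentially fast \cite{DO}. Okuyama \cite{Okuyama}, continuing \cite{OV}, showed that it also governs the zeros of the derivatives of iterated polynomials. In higher dimension, Dinh and Sibony \cite[Conjecture 1.4]{DS08} conjectured that
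\begin{equation}\label{eq:conj}
 \lim_{n\to\infty}\frac{(f^n)^*[H]}{d^{pn}\deg H}=T^p
\end{equation}
for every subvariety $H$ of pure codimension $p$ which meets each $E\in\cE(f)$ {\em properly}, meaning that $H\cap E$ is empty or of codimension $p$ in $E$. The quantitative form of their conjecture asks for an exponential speed; see \cite{DS11} and \cite[Conjecture 1.1]{Taflin}.

For $p=k$, convergence is established in \cite{FS,BD,DS03} and an exponential speed in \cite{DS10}. For $p=1$, convergence is treated in \cite{FS,FJ,Guedj,DS08,Parra}, and Taflin \cite{Taflin} obtained a speed for Zariski generic hypersurfaces. For $1<p<k$, \eqref{eq:conj} holds for linear $H$ outside a pluripolar set \cite{RS}. An exponential speed is known for Zariski generic $f$ \cite{DS09}, and for currents which are smooth near an invariant set where the iterates have large multiplicities \cite{Ahn}; see also \cite{AV}. That set may be non-empty even if $\cE(f)=\emptyset$.

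We show that multiplicities impose no further condition. A {\em $p$-frame} for $f$ is a union
\[
 \Lambda=\bigcup_{E\in\cE(f)}\Lambda_E,\qquad \Lambda_E\subset E\ \text{ linear},\quad \dim\Lambda_E=\min\{p-1,\dim E\}.
\]
A subvariety of pure codimension $p$ meets all the exceptional subspaces properly if and only if it is disjoint from some $p$-frame. We use the chordal distance, which is at most $1$, and put $\dist(\cdot,\emptyset)=1$.

\begin{mainth}\label{th:main}
Let $f$ be a holomorphic endomorphism of $\bP^k$ of degree $d>1$. There are $C>0$ and $\lambda>1$, depending only on $f$, such that for every $1\le p\le k$, every $p$-frame $\Lambda$, every $S\in\cC_p$, every smooth $(k-p,k-p)$-form $\varphi$ and every $n\ge0$,
\[
 \bigl|\bigl\langle d^{-pn}(f^n)^*S-T^p,\varphi\bigr\rangle\bigr|
 \le C\Bigl(1+\log\frac1{\dist(\supp S,\Lambda)}\Bigr)\lambda^{-n}\|\varphi\|_{C^2}.
\]
\end{mainth}

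For $p=k$ this is \cite[Theorem 1.3]{DS10}. We do not determine the best $\lambda$.

\begin{corollary}\label{cor:var}
If $H$ meets every $E\in\cE(f)$ properly, then \eqref{eq:conj} holds with error $O(\lambda^{-n})$. More generally, $d^{-pn}(f^n)^*S\to T^p$ at this rate for every $S\in\cC_p$ which is smooth near some $p$-frame.
\end{corollary}

\begin{corollary}\label{cor:unique}
The following are equivalent:
\begin{enumerate}
\item $\cE(f)=\emptyset$;
\item for every $p$, $d^{-pn}(f^n)^*S\to T^p$ exponentially fast, uniformly in $S\in\cC_p$;
\item for every $p$, $T^p$ is the only $S\in\cC_p$ satisfying $f^*S=d^pS$.
\end{enumerate}
\end{corollary}

The first half of the proof is an inequality in the spirit of the second main theorem of Nevanlinna theory. Put $\kappa=(k+1)^2$, and regard $B=\{\xi\in\bC^\kappa:|\xi|<2\}$ as a ball of square matrices. Let $\tau_\xi$ be the automorphism of $\bP^k$ with matrix $I+\xi/4$. Given $S\in\cC_p$ and $R\in\cC_{k-p+1}$, pull $R\otimes S$ back by the submersion $(y,\xi)\mapsto(y,\tau_\xi y)$ and push the result forward to $B$. This gives a positive closed $(1,1)$-current $\Xi_{S,R}$, which depends continuously on $(S,R)$. For subvarieties, it is carried by the set of $\xi$ for which $\tau_\xi(R)$ meets $S$. We define the {\em excess} of $S$ at the scale $e^{-s}$, $s\ge0$, by
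\begin{equation}\label{eq:excess}
 \delta(S,s):=\sup_{R\in\cC_{k-p+1}}e^{2(\kappa-1)s}\int_{|\xi|\le e^{-s}}\Xi_{S,R}\wedge(\ddc|\xi|^2)^{\kappa-1}.
\end{equation}
By Lelong's monotonicity and compactness, it is non-increasing in $s$, uniformly bounded, and upper semicontinuous in $S$. It is akin to the densities of \cite{DS18}.

\begin{mainth}\label{th:excess}
There is $C>0$, depending only on $f$, such that for all $S\in\cC_p$, $n,s\ge1$ and all smooth $(k-p,k-p)$-forms $\varphi$,
\[
 \bigl|\bigl\langle d^{-pn}(f^n)^*S-T^p,\varphi\bigr\rangle\bigr|
 \le C\Bigl(\sqrt{\delta(S,s)}+\frac{n+s}{d^n}\Bigr)\|\varphi\|_{C^2}.
\]
\end{mainth}

For $p=1$, $\lim_{s\to\infty}\delta(S,s)$ is a constant multiple of the largest Lelong number of $S$. Thus Theorem \ref{th:excess} extends to all bidegrees Guedj's theorem \cite{Guedj} on currents without Lelong numbers. Its proof develops the volume estimates by the Jacobian used in \cite{FS,Guedj}.

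The second half shows that the excess of the pullbacks decays exponentially. For points, Dinh and Sibony \cite{DS10} discard the few backward orbits which stay near the set of large multiplicity. A piece of a current of positive dimension cannot simply be discarded, since it is not closed. We control its boundary by currents of smaller dimension, and project the pieces near an exceptional subspace into that subspace. This leads to a double induction, in which it is essential to treat all currents uniformly.

\begin{notation}
Positivity of forms and currents is meant in the strong sense, and $\ddc\log|t|$ is the Dirac mass at $0\in\bC$; see \cite{Demailly} for background. The mass of a current $S$ is $\|S\|$. Pullback by a finite surjective holomorphic map of manifolds extends continuously from smooth positive closed forms to positive closed currents \cite{DS07}. The letter $C$ denotes positive constants, which may change from line to line and depend only on $f$ and on data chosen in terms of $f$. We always write $D:=d^n$.
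\end{notation}

\subsection*{Organization of the article}
Section \ref{sec:excess} contains the proof of Theorem \ref{th:excess}. In Section \ref{sec:main} we state the decay of the excess as Theorem \ref{th:decay}, derive Theorem \ref{th:main} and its corollaries from it, and then prove it.

\section{Proof of Theorem \ref{th:excess}}\label{sec:excess}

\subsection{Families of translates}\label{sec:translates}
Fix a smooth, unitarily invariant probability measure with compact support in $\{\zeta\in\bC^\kappa:|\zeta|<1\}$, and write $\bE$ for the average in $\zeta$. If $Q$ is a current of order zero and $0<\epsilon\le1$, then $\bE\,\tau_{\epsilon\zeta}^*Q$ is smooth and
\begin{equation}\label{eq:reg}
 \|\bE\,\tau_{\epsilon\zeta}^*Q\|_{C^1}\le C\epsilon^{-C}\|Q\|.
\end{equation}
The same holds for $\bE(\tau_{\epsilon\zeta})_*Q$; see \cite[\S2.1]{DS09}. For $|t|\le1$ and $j\ge0$, put
\[
 \Psi_j(x,t):=\tau_{t\zeta}(f^j(x)).
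\]
For a smooth $S\in\cC_p$ and any $R\in\cC_{k-p+1}$, Crofton's formula for $\Xi_{S,R}$ gives
\begin{equation}\label{eq:crofton}
 \bE\int_{|t|\le e^{-s}}R\wedge\Psi_0^*S\le C\delta(S,s)\le C\qquad(s\ge0).
\end{equation}
For $0\le\sigma\le\sigma'\le\infty$, let
\[
 \gamma_{\sigma,\sigma'}(t):=\int_\sigma^{\sigma'}1_{\{|t|\le e^{-v}\}}\,dv.
\]
Then $\ddc\gamma_{\sigma,\sigma'}$ is the uniform probability measure on $\{|t|=e^{-\sigma}\}$ minus the one on $\{|t|=e^{-\sigma'}\}$. We refer to this as Jensen's formula. Averaging in $\zeta$ includes averaging over such circles.

If $U$ is a smooth $(p-1,p-1)$-form, then $(f^n)^*U$ has mass at most $CD^{p-1}\|U\|_\infty$. Together with $g_n-g=O(1/D)$, this gives
\begin{equation}\label{eq:smooth}
 |\langle D^{-p}(f^n)^*(\omega^p+\ddc U)-T^p,\varphi\rangle|\le C(1+\|U\|_\infty)D^{-1}\|\varphi\|_{C^2}.
\end{equation}

\subsection{Estimates on the Jacobian}
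The differential of $f^n$ has norm at most $C^n$. Hence, for a large constant $c$, the function
\[
 J:=k\log\frac{(f^n)^*\omega^k}{\omega^k}-cn
\]
satisfies $J\le0$ and $e^{J/k}\omega\le(f^n)^*\omega$. By the Poincar\'e--Lelong formula, $\ddc J=\theta^+-\theta^-$, where $\theta^\pm$ are positive and closed of mass at most $CD$, and $\theta^-$ is a multiple of $(f^n)^*\omega$.

Since $x\log(1/x)\le1$, we have $\int -J\,\omega_n^k\le Cn$. Replacing one factor $\omega_n$ by $\omega=\omega_n-\ddc g_n$ changes such an integral by $O(D)$, by Stokes' formula and $|g_n|\le C$. Therefore
\begin{equation}\label{eq:jac}
 \int -J\,\omega_n^p\wedge\omega^{k-p}\le CD.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:excess}]
We may assume that $s\le D$, that $\varphi$ is real with $\|\varphi\|_{C^2}\le1$, and, by upper semicontinuity, that $S$ is smooth. Put
\[
 \delta:=\delta(S,s),\qquad W:=D^{-p}\Psi_n^*S,\qquad\Theta:=W\wedge\omega^{k-p}.
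\]
Integrals involving $t$ are taken over $|t|\le1$. By Jensen's formula, \eqref{eq:reg} and \eqref{eq:smooth},
\begin{equation}\label{eq:first}
 \langle D^{-p}(f^n)^*S-T^p,\varphi\rangle=\bE\int\log|t|\,\ddc\varphi\wedge W+O(1/D).
\end{equation}
If $\theta$ is a positive closed $(1,1)$-current on $\bP^k$, then $(f^n)_*(\theta\wedge\omega^{k-p})$ has mass $D^{p-1}\|\theta\|$. So \eqref{eq:crofton} gives, for every $\sigma>0$,
\begin{equation}\label{eq:count}
 \bE\int\theta\wedge\Theta\le\frac{C\|\theta\|}D,\qquad
 \bE\int\gamma_{0,\sigma}\,\theta\wedge\Theta\le C(s+\sigma\delta)\frac{\|\theta\|}D.
\end{equation}
Put $u_1:=\max\{\log|t|,J\}$ and $u_2:=\max\{u_1,-\sigma\}$. We estimate the contributions to \eqref{eq:first} of the three terms in
\[
 \log|t|=u_2-(J-\log|t|)^++(u_1-u_2).
\]

Since $|u_2|\le\gamma_{0,\sigma}$, the first term contributes $O((s+\sigma\delta)/D)$ by \eqref{eq:count}.

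For the second term, the change of variable $y=f^n(x)$ gives
\[
 \int\frac{e^J}{|t|}\,\omega\wedge\Theta
 \le\int\frac1{|t|}(f^n)^*\omega^{k-p+1}\wedge W
 =D^{k-p}\int\frac1{|t|}\,\omega^{k-p+1}\wedge\Psi_0^*S\le CD^{k-p}.
\]
For the last inequality, use the variables $(\tau_{t\zeta}y,t)$. In them the factor $\omega$ is at most $C(\omega+\ddc|t|^2)$, and $S\wedge\omega^{k-p+1}=0$. As $x^+\le k\log D+D^{-k}e^x$, this and \eqref{eq:count} show that the second term contributes $O(n/D)$.

For the third term, let $I_u(\sigma)$ be the mean, over $\zeta$ and $|t|=e^{-\sigma}$, of $\int_{\bP^k\times\{t\}}u\,\Theta$. Jensen's formula reads
\[
 I_u(0)-I_u(\sigma)=\bE\int\gamma_{0,\sigma}\,\ddc u\wedge\Theta.
\]
By \eqref{eq:reg} and \eqref{eq:jac}, $-I_J(0)\le CD$. Using \eqref{eq:count} for $\theta^+$, we get $-I_J(\sigma)\le C(D+\sigma\delta)$. For $u\in\{u_1,u_2\}$ we have $J\le u\le0$ and $\theta^-+\ddc u\ge0$, so that
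\[
 \sigma\,\bE\int_{|t|\le e^{-\sigma}}(\theta^-+\ddc u)\wedge\Theta
 \le\bE\int\gamma_{0,\sigma}\,\theta^-\wedge\Theta-I_J(\sigma)\le C(D+\sigma\delta).
\]
The function $u_1-u_2$ is supported in $\{|t|\le e^{-\sigma}\}$. Hence
\[
 \Bigl|\bE\int(u_1-u_2)\,\ddc\varphi\wedge W\Bigr|
 =\Bigl|\bE\int\varphi\wedge\ddc(u_1-u_2)\wedge W\Bigr|\le C(D/\sigma+\delta).
\]
The total error is thus at most $C\bigl(D/\sigma+\delta+(n+s+\sigma\delta)/D\bigr)$. We conclude by optimizing in $\sigma$, since $\delta\le C$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

\begin{mainth}\label{th:decay}
Suppose that $f^{-1}(E)=E$ for every $E\in\cE(f)$. There are $A,\eta,n_0>0$, depending only on $f$, such that
\[
 \delta\bigl(d^{-pn}(f^n)^*S,\,d^{An}\bigr)\le d^{-\eta n}
\]
whenever $n\ge n_0$, $S\in\cC_p$, and $\dist(\supp S,\Lambda)>\exp(-d^n)$ for some $p$-frame $\Lambda$.
\end{mainth}

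Let us deduce Theorem \ref{th:main}. Some iterate $f^l$ satisfies the hypothesis, and $\cE(f^l)=\cE(f)$. Given a large $n'$, let $n$ be the largest multiple of $l$ with $(A+1)n\le n'/2$. If $\dist(\supp S,\Lambda)>\exp(-d^n)$, apply Theorem \ref{th:excess} to $d^{-pn}(f^n)^*S$ and $f^{n'-n}$, with $s=d^{An}$. For $\|\varphi\|_{C^2}\le1$, the error at time $n'$ is at most $C(d^{-\eta n/2}+n'd^{-n'/2})$. Otherwise the trivial bound $C$ is at most $Cd^{-n}\log(1/\dist(\supp S,\Lambda))$. Since $n$ is comparable to $n'$, Theorem \ref{th:main} follows.

The first assertion of Corollary \ref{cor:var} is now immediate. For the second, average linear subspaces of codimension $p$ disjoint from $\Lambda$. This gives smooth forms $\Phi\in\cC_p$ which vanish near $\Lambda$ and are strictly positive on any prescribed compact set disjoint from $\Lambda$. By Hodge theory, $S-\Phi=\ddc U$ with $U$ real and smooth wherever $S$ is. Let $\chi$ be a smooth function equal to $1$ near $\Lambda$ and supported where $S$ is smooth. For another such form $\Phi'$ and a large $c$, the current $S-\ddc(\chi U)+c\Phi'$ is positive and vanishes near $\Lambda$. Apply Theorem \ref{th:main} to it, and \eqref{eq:smooth} to the smooth difference.

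In Corollary \ref{cor:unique}, Theorem \ref{th:main} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. If $E\in\cE(f)$ has codimension $p$, the average of $[E]$ over its cycle is fixed by $d^{-p}f^*$. It differs from $T^p$, which charges no proper subvariety. So (3)$\Rightarrow$(1).

For the rest of the paper, $f$ is as in Theorem \ref{th:decay}.

\subsection{Facts from \cite{LM} and \cite{DS10}}
The first fact is due to Luo and Meng. As it is recent, we include a proof, which like theirs rests on residues and the Cayley--Bacharach property.

\begin{lemma}\label{lem:linear}
Every $E\in\cE(f)$ is linear.
\end{lemma}

\begin{proof}
Let $r=\dim E\ge1$, $c=k-r$ and $F=f^n$ with $n$ large. General linear forms $\ell_1,\dots,\ell_r$ cut $E$ transversally at points $a_1,\dots,a_{\deg E}$. Each $Z_i=F^{-1}(a_i)$ consists of $D^r$ smooth points of $E$ at which $F|_E$ is unramified. Let $m_1,\dots,m_c$ be linear forms defining the tangent space of $E$ at $a_1$.

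Near $x\in Z_1$ and $a_1$, choose coordinates $(v,w)$ with $E=\{w=0\}$ and $F(v,w)=(v,\phi(v,w))$. The Jacobian of a zero-dimensional complete intersection generates its socle. Apply this on the slices $\{v+Mw=\text{const}\}$ for all small matrices $M$. It follows that every $c\times c$ minor of $d\phi$ is annihilated by $w$ modulo $(\phi)$, and that $\det\partial_w\phi\notin(v,\phi)$. Modulo $(v,\phi)$, these minors generate the same ideal as those of $d(m\circ F)$. So a general combination $Q$ of the latter, a form of degree $c(D-1)$, generates the socle of the fiber of $F$ at each point of $Z_1$. The global residue theorem for $PQ/\bigl(\prod m_i\circ F\prod\ell_i\circ F\bigr)$ then gives a non-trivial linear relation among the values on $Z_1$ of the forms $P$ of degree $rD-r-1$.

Now use the Koszul complex of the $\ell_i\circ F$ on $E$, with Serre vanishing and duality. Every relation among the values of these $P$ on $\bigcup_iZ_i$ is given by the residues of $P\alpha/\prod\ell_i\circ F$, for a section $\alpha$ of the dualizing sheaf of $E$ twisted by $\mathcal O(r+1)$. If $\deg E\ge2$, our relation yields $\alpha\ne0$ vanishing on $Z_2$. Then $Z_2$ lies on a hypersurface of $E$ of degree bounded independently of $n$. B\'ezout's theorem gives $D^r=\#Z_2=O(D^{r-1})$, a contradiction.
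\end{proof}

A {\em weight} on a product of projective spaces is a function $w=c-\log\|P\|\ge1$, where $P$ is a non-zero tuple of sections of a line bundle with its Fubini--Study metric. Every proper algebraic subset $V$ is the polar set of a weight $w_V$. By \L ojasiewicz's inequality, $w_V$ is comparable to $1-\log\dist(\cdot,V)$. For linear $V$ we take $w_V$ equal to the latter function.

Let $E\in\cE(f)\cup\{\bP^k\}$ have positive dimension, and restrict $f$ to $E$. Put
\begin{equation}\label{eq:weight}
 w:=1+\sum_{E'\in\cE(f),\ E'\subsetneq E}w_{E'}\quad\text{on }E.
\end{equation}
Fibers of $f^j|_E$ are counted with multiplicity. The distance between two fibers is the minimum, over bijections between them, of the largest distance between matched points. Iterating \cite[Proposition 4.1]{DS10} gives
\begin{equation}\label{eq:holder}
 \dist(f^{-j}y,f^{-j}y')\le C\dist(y,y')^{d^{-kj}}\qquad(y,y'\in E).
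\end{equation}

\begin{lemma}\label{lem:loj}
For every $\epsilon\in(0,1)$ there are an algebraic set $V\subsetneq E$ and $L\ge1$ such that, for all $y,y'\in E$ and $j\ge0$:
\begin{enumerate}
\item $\dist(f^{-j}y,f^{-j}y')\le e^{L(j+w_V(y))}\dist(y,y')^{d^{-\epsilon j}/L}$;
\item the proportion of $x\in f^{-j}y$ with $w_V(x)>L(j+w(y))$ is at most $Le^{-j/L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[\S3, Corollary 4.4 and Lemma 4.5]{DS10}, there are $V\subsetneq E$ with $f(V)\subset V$ and integers $j_0,j_1\ge1$ with two properties. First,
\[
 \dist(f^{-j_0}y,f^{-j_0}y')\le e^{Cw_V(y)}\dist(y,y')^{d^{-\epsilon j_0}}.
\]
(The cited bound involves the distances of both points to $V$, but the inequality is trivial if $2\dist(y,y')\ge\dist(y,V)$.) Second, every $y$ has a preimage $x$ under $f^{j_1}$ with $w_V(x)\le Cw(y)$.

Since $f$ is Lipschitz, taking a preimage divides the distance to a forward invariant set by at most a constant. So (1) follows by iterating the first property and using \eqref{eq:holder} for the remaining steps, which are fewer than $j_0$. For (2), cut a random backward orbit into blocks of length $j_1$. In each block it chooses a preimage as in the second property with conditional probability at least $d^{-kj_1}$. If it does so once, its endpoint satisfies $w_V(x)\le C(j+w(y))$.
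\end{proof}

\subsection{Test forms for the excess}

\begin{lemma}\label{lem:forms}
There is a constant $C_0$ with the following property. For $R\in\cC_{k-p+1}$ and $s\ge1$, there are smooth positive $(q,q)$-forms $N_q$ on $\bP^k$, $0\le q\le k$, such that, with
\begin{equation}\label{eq:Omega}
 \Omega_0:=C_0,\qquad\Omega_{q+1}:=C_0\,\omega^{q+1}-s\,\ddc N_q,
\end{equation}
the following hold:
\begin{enumerate}
\item $N_q\le2\Omega_q$ and $\|N_q\|_{C^2}\le e^{Cs}$;
\item $\int_EN_q\wedge\omega^{r-q}\le C/s$ for every linear $E$ of dimension $r\ge q+p$;
\item for $S\in\cC_p$, the quantity under the supremum in \eqref{eq:excess} is at most $C\int S\wedge N_{k-p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\psi:=\frac12\log(|\xi|^2+e^{-2s})-1$, so that $-2s\le\psi\le0$ on $B$. Fix a smooth compactly supported $\varrho:B\to[0,1]$ equal to $1$ on $\{|\xi|\le1\}$. Let $\mu(x,\xi):=\tau_\xi^{-1}x$, and let $\pr:\bP^k\times B\to\bP^k$ be the projection. Define
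\[
 Q_q:=(\ddc\psi)^{\kappa-k+p-1+q}\wedge\mu^*R,\qquad N_q:=s^{-1}\pr_*(-\varrho\psi\,Q_q).
\]
The map $(\pr,\mu)$ is a submersion. Hence, if $\alpha$ is a smooth form on $B$ supported in $\supp\varrho$, then $\pr_*(\alpha\wedge\mu^*R)$ is smooth, with $C^j$-norm at most $C\|\alpha\|_{C^j}$ for $j\le2$. This bounds $\|N_q\|_{C^2}$. Since $\psi$ is bounded in $C^2$ on $\{|\xi|\ge1/2\}$, it also shows that $s\,\ddc N_q+\pr_*(\varrho Q_{q+1})$ is uniformly bounded. So $2\Omega_q\ge2\pr_*(\varrho Q_q)\ge N_q$ for $q\ge1$, if $C_0$ is large.

Let $Q$ be a positive closed current on $\bP^k\times B$ of bounded mass near $\bP^k\times\supp\varrho$, and let $u_i\in\{\psi,e^\psi\}$. Then
\begin{equation}\label{eq:stokes}
 \int\varrho\,\ddc u_1\wedge\dots\wedge\ddc u_j\wedge Q\le C.
\end{equation}
Indeed, by Stokes' formula we may modify the $u_i$ inside the unit ball so as to make them bounded in $C^2$. Taking $Q=[\{x\}\times B]\wedge\mu^*R$ gives $N_0(x)\le C$, which completes (1).

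For (2), put $\beta:=\mu^*\omega+\ddc|\xi|^2$. We have $\pr^*\omega\le C\beta$ and $\mu^*(\omega^p\wedge R)=0$. Moreover,
\[
 -\psi\,\ddc|\xi|^2\le e^{-\psi}\ddc|\xi|^2\le C\ddc e^\psi.
\]
Hence, by \eqref{eq:stokes},
\[
 s\int_EN_q\wedge\omega^{r-q}\le C\int_{E\times B}\varrho\,\ddc e^\psi\wedge\beta^{r-q-1}\wedge Q_q\le C.
\]
Finally, $\int S\wedge N_{k-p}=s^{-1}\int-\varrho\psi\,(\ddc\psi)^{\kappa-1}\wedge\Xi_{S,R}$. On $\{|\xi|\le e^{-s}\}$ we have $-\psi\ge s$ and $e^{2s}\ddc|\xi|^2\le C\ddc\psi$. This gives (3).
\end{proof}

\subsection{The inductive statement}
Put $a:=k(k+1)$, and fix $A\ge a+1$ so large that $\omega_n^i\le D^{A-1}\omega^i$ for all $n$ and $i$. From now on $n$ is large and $s:=D^A$. We fix a $p$-frame $\Lambda$, a current $R\in\cC_{k-p+1}$, and the forms of Lemma \ref{lem:forms}. All constants, and all lower bounds required of $n$, are independent of $\Lambda$, of $R$ and of the currents $S$ below.

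Let $E\in\cE(f)\cup\{\bP^k\}$ and $r:=\dim E$. We work on $X:=\bP^k\times E$, with points $(z,y)$. The coordinate $z$ records the original position of a point, while $y$ will be moved. The map $f$ acts on $y$ only, and the forms $\omega,N_q,\Omega_q$ are taken in $y$. Masses are measured by $\tom:=\omega_z+\omega$, where $\omega_z$ is the Fubini--Study form in $z$. The symbols $\tau_\xi,\bE,\Psi_j$ of \S\ref{sec:translates} now refer to the projective space $E$, and the maps leave $z$ fixed.

For $0\le q\le r$, let $\cS(E,q)$ be the set of positive closed currents on $X$ of bidimension $(q,q)$ and mass at most $1$ whose support is contained in
\[
 \{z:\dist(z,\Lambda)>e^{-D}\}\times E.
\]
Smooth forms are dense in $\cS(E,q)$, by regularization with automorphisms of $X$. For $S\in\cS(E,q)$, a bounded Borel function $\chi\ge0$ on $X$ and $\sigma\ge0$, put
\begin{gather*}
 \cN(\chi S):=D^{q-r}\int(\chi\circ f^n)\,(f^n)^*S\wedge N_q,\qquad
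 \cN_\sigma(\chi S):=\bE\,\cN\bigl(\tau_{e^{-\sigma}\zeta}^*(\chi S)\bigr),\\
 \cM_\sigma(\chi S):=\frac\sigma s\,D^{q-r}\,\bE\int_{|t|\le e^{-\sigma}}\Psi_n^*(\chi S)\wedge\Omega_{q+1}.
\end{gather*}
The last quantity is used only for smooth $S$. For continuous $\chi$, the first two are continuous in $S$. Since $N_q\le2\Omega_q$ and $\Omega_q$ is cohomologous to $C_0\omega^q$, we have
\begin{equation}\label{eq:trivial}
 \cN(S)\le2C_0.
\end{equation}
If $E'\subset E$ is exceptional and $S\in\cS(E',q)$, then $\cN(\chi S)$ is the same whether computed in $E'$ or in $E$. For $S$ smooth on $\bP^k\times E'$ this follows from $(f^n|_E)^*[E']=D^{r-\dim E'}[E']$, and the general case follows by continuity.

Finally, let $w_\Delta(z,y):=1-\log\dist(z,y)$, which is a weight, and put
\[
 \sigma(\eta):=sD^{1-\eta},\qquad U(\eta):=\{w_\Delta>\sigma(\eta)\}\subset X.
\]

\begin{proposition}\label{prop:key}
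Let $0\le q\le r$, with $q\le k-p$ if $E=\bP^k$. There is $\eta\in(0,1/2]$ such that for all large $n$ and all $S\in\cS(E,q)$,
\begin{align}
 \cN(1_{U(\eta)}S)&\le D^{-\eta},\label{eq:A}\\
 \cM_\sigma(1_{U(\eta)}S)&\le D^{-\eta}\qquad\text{if $S$ is smooth and }\sigma\ge\sigma(\eta).\label{eq:B}
\end{align}
\end{proposition}

Theorem \ref{th:decay} follows from \eqref{eq:A} and Lemma \ref{lem:forms}(3): take $E=\bP^k$ and $q=k-p$, and push $2^{-q}S$ forward by the diagonal embedding.

Both estimates become weaker as $\eta$ decreases. If $r<p$, then $\Lambda_E=E$, so $U(1/2)$ misses $\supp S$ and there is nothing to prove. We therefore assume $r\ge p$ and argue by induction on $r$, and then on $q$. Fix $b\in(0,1/8]$ such that the proposition holds with $\eta=4b$ for $(E,q-1)$, if $q\ge1$, and for all exceptional $E'\subsetneq E$.

\subsection{The volume swept by small translations}

\begin{lemma}\label{lem:sweep}
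Let $W$ be a smooth positive closed form of bidimension $(q+1,q+1)$ on $X\times\{|t|<2\rho\}$. Assume that its slices in $t$ have mass at most $1$, and that $\int W\wedge\tom^{q+1}\le e^{-\sigma}$ with $\sigma\ge0$. Let $j\ge0$, $h\ge j+1$ and $0<\alpha\le1$. Let $\chi:E\to[0,1]$ be smooth with $\|\chi\|_{C^2}\le e^h$ and
\[
 \dist(f^{-j}y,f^{-j}y')\le e^h\dist(y,y')^\alpha\qquad(y\in\supp\chi,\ y'\in E).
\]
Then
\[
 \int_{|t|\le\rho}(f^j)^*(\chi W)\wedge\tom^{q+1}\le\exp(Ch-\alpha^{k+1}\sigma/C).
\]
\end{lemma}

\begin{proof}
Rescale $t$ so that $\rho=1$, and put $\vartheta:=\omega_z+(f^j)_*\omega$. We have
\[
 (f^j)_*\omega=d^{(r-1)j}\omega-\ddc(f^j)_*g_j,
\]
where $g_j$ is bounded and $C^j$-Lipschitz. So $\vartheta$ has continuous local potentials bounded by $e^{Ch}$. For $0<\epsilon\le1$, let $\vartheta_\epsilon:=\bE\,\tau_{\epsilon\zeta}^*\vartheta$. By \eqref{eq:reg} and the hypothesis,
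\[
 0\le\vartheta_\epsilon\le e^{Ch}\epsilon^{-C}\tom,\qquad
 \vartheta-\vartheta_\epsilon=\ddc\phi_\epsilon,\qquad|\phi_\epsilon|\le e^{Ch}\epsilon^\alpha\ \text{ on }\supp\chi.
\]
Fix a smooth $\gamma(t)\in[0,1]$, equal to $1$ for $|t|\le1$ and to $0$ for $|t|\ge3/2$, and put
\[
 I_i:=\int\gamma\chi\,\vartheta^i\wedge\tom^{q+1-i}\wedge W.
\]
By the Chern--Levine--Nirenberg inequality, $\vartheta^i\wedge W$ has mass at most $e^{Ch}$ on $\{|t|\le3/2\}$. Integration by parts gives
\[
 I_{i+1}\le e^{Ch}(\epsilon^{-C}I_i+\epsilon^\alpha).
\]
If $I_i\le e^{Ch-\sigma'}$, the choice $\epsilon=e^{-\sigma'/(2C)}$ yields $I_{i+1}\le e^{C'h-\alpha\sigma'/C'}$. Starting from $I_0\le e^{-\sigma}$, we obtain the stated bound for $I_{q+1}$. Finally, $(f^j)_*(\tom^{q+1})\le d^{rj}\vartheta^{q+1}$. This is clear off the critical values, and the left side does not charge them.
\end{proof}

Let $S\in\cS(E,q)$ be smooth. In the variables $(z,\tau_{t\zeta}y,t)$ we see that $\Psi_0^*S\wedge\tom^{q+1}$ has mass $O(\rho^2)$ on $\{|t|<2\rho\}$. Lemma \ref{lem:sweep} with $\chi=1$, together with \eqref{eq:holder}, then gives for every $\zeta$
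\begin{equation}\label{eq:sweep}
 \int_{|t|\le e^{-v}}\Psi_j^*S\wedge\tom^{q+1}\le\exp\bigl(C(j+1)-d^{-aj}v/C\bigr)\qquad(j\ge0,\ v\ge1).
\end{equation}
This holds for every $q$, independently of the induction.

\subsection{Cutting currents}
A smooth function $\chi:X\to[0,1]$ is a {\em $\sigma$-cutoff} if there is a smooth positive closed $(1,1)$-form $\theta$ with $\|\theta\|\le C$ such that
\[
 \pm\ddc\chi\le\theta/\sigma,\qquad d\chi\wedge d^c\chi\le\theta/\sigma.
\]
This property is preserved by $\chi\mapsto1-\chi$, by products of boundedly many factors, and by decreasing $\sigma$. Also, $\chi\circ f^m$ is a $(\sigma/d^m)$-cutoff.

Fix a smooth non-decreasing function $c$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty]$. For a fixed weight $w'$ and $\sigma\ge1$, put
\[
 \chi[w',\sigma]:=c(w'/\sigma).
\]
This is a $\sigma$-cutoff of $C^2$-norm at most $e^{C\sigma}$. To see this, write $c(-x)=c_1(x)-c_2(x)$, where the $c_i$ are smooth, convex, non-decreasing, Lipschitz, and constant near $-\infty$. The functions $\sigma c_i(-w'/\sigma)$ are smooth and have $\ddc\ge-C\tom$, which bounds $\pm\ddc\chi$. The same applies to $c^2$, and $d\chi\wedge d^c\chi=\frac12\ddc\chi^2-\chi\ddc\chi$.

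The next lemma says that a piece of a current obeys \eqref{eq:trivial} almost as if it were closed.

\begin{lemma}\label{lem:mass}
Let $S\in\cS(E,q)$ be smooth, let $0\le m\le n$, and let $\chi$ be a $\sigma$-cutoff supported in $f^{-m}(U(4b))$. Then
\[
 D^{q-r}\int(\chi\circ f^{n-m})\,(f^n)^*S\wedge N_q
 \le C\int\frac{(f^m)_*\chi}{d^{rm}}\,S\wedge\omega^q+Cd^{km}\,\frac{sD}\sigma\,D^{-4b}.
\]
\end{lemma}

\begin{proof}
For $q=0$ use $N_0\le2C_0$. For $q\ge1$, we have
\[
 \tfrac12N_q\le\Omega_q=C_0\omega_n^q-C_0\ddc\Bigl(g_n\sum_{i<q}\omega^i\wedge\omega_n^{q-1-i}\Bigr)-s\,\ddc N_{q-1}.
\]
The first term gives the integral in the statement. In the other two, move $\ddc$ onto $\chi\circ f^{n-m}$. A computation in cohomology bounds the contribution of the second term by $CD/\sigma$, which suffices since $s\ge D$. For the third, put $S':=(f^m)_*\theta\wedge S$. It belongs to $Cd^{km}\cS(E,q-1)$, and
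\[
 (f^{n-m})^*\theta\wedge(f^n)^*S\le(f^n)^*S',
\]
as one checks off a proper analytic subset. So the third term contributes at most $(sD/\sigma)\cN(1_{U(4b)}S')$, and \eqref{eq:A} for $q-1$ applies.
\end{proof}

By \eqref{eq:Omega}, the function $\sigma\mapsto\cN_\sigma(S)$ is nearly increasing and concave. This also survives cutting.

\begin{lemma}\label{lem:concave}
Let $S\in\cS(E,q)$, let $\chi$ be a $\sigma(2b)$-cutoff supported in $U(4b)$, and let $\sigma\ge2\sigma(4b)$. Then:
\begin{enumerate}
\item $|\cN_\sigma(\chi S)-\cN(\chi S)|\le C/D$ if $\sigma\ge s^2$;
\item $\cN_\sigma(\chi S)\le\cN(\chi S)+CnD^{-b}$;
\item $\cN_{2^j\sigma}(\chi S)\le3^j\bigl(\cN_\sigma(\chi S)+CD^{-b}\bigr)$ for every integer $j\ge0$;
\item $\cM_{2\sigma}(\chi S)\le2\cN(\chi S)+CnD^{-b}$ if $S$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume that $S$ is smooth. Put $W:=D^{q-r}\Psi_n^*S$ and $\hat\chi:=\chi\circ\Psi_n$. Let $\gamma$ be either $\gamma_{\sigma,2\sigma}$ or $2\gamma_{\sigma/2,\sigma}-\gamma_{\sigma,2\sigma}$. In both cases $0\le\gamma\le\sigma$, and $\gamma=0$ for $|t|\ge e^{-\sigma/2}$. By Stokes' formula,
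\begin{equation}\label{eq:identity}
 \bE\int\ddc(\gamma\hat\chi)\wedge W\wedge N_q
 =\frac1s\,\bE\int\gamma\hat\chi\,W\wedge(C_0\omega^{q+1}-\Omega_{q+1}).
\end{equation}
We estimate the terms containing a derivative of $\hat\chi$. They vanish if $q=0$, as $S$ then has top degree; in that case put $x=0$. If $q\ge1$, put
\[
 x:=D^{2b}\cM_{\sigma/2}(1_{U(4b)}\theta\wedge S).
\]
Then $x\le CD^{-2b}$ by \eqref{eq:B} for $q-1$. Since $N_q\le2\Omega_q$,
\[
 \Bigl|\bE\int\gamma\,\ddc\hat\chi\wedge W\wedge N_q\Bigr|
 +\sigma\,\bE\int_{|t|\le e^{-\sigma/2}}d\hat\chi\wedge d^c\hat\chi\wedge W\wedge N_q\le Cx.
\]
Applying \eqref{eq:trivial} to the slices gives $\int d\gamma\wedge d^c\gamma\wedge W\wedge N_q\le C\sigma$. So the mixed terms are $O(\sqrt x)$ by the Cauchy--Schwarz inequality. By \eqref{eq:sweep}, the term with $\omega^{q+1}$ in \eqref{eq:identity} is at most
\[
 x':=(\sigma/s)\exp(Cn-D^{-a}\sigma/C),
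\]
and $x'\le1/D$ because $\sigma\ge s\ge D^{a+1}$. We have shown that
\begin{equation}\label{eq:almost}
 \bE\int\hat\chi\,\ddc\gamma\wedge W\wedge N_q+\frac1s\,\bE\int\gamma\hat\chi\,W\wedge\Omega_{q+1}
 =O(\sqrt x+x')=O(D^{-b}).
\end{equation}
The second integral is non-negative. Omitting the argument $\chi S$, the two choices of $\gamma$ give
\begin{equation}\label{eq:dyadic}
 \cN_\sigma+\tfrac12\cM_{2\sigma}\le\cN_{2\sigma}+CD^{-b},\qquad
 2\cN_{\sigma/2}+\cN_{2\sigma}\le3\cN_\sigma+CD^{-b}.
\end{equation}
The second inequality implies (3).

Suppose that $\sigma\ge s^2$. Apply \eqref{eq:sweep} to $S$ and $\theta\wedge S$, and use $\|\Omega_i\|_\infty\le e^{Cs}$. This shows that $x$, $x'$ and the second term of \eqref{eq:almost} are all at most $e^{-\sqrt\sigma}$. Hence $|\cN_{2\sigma}-\cN_\sigma|\le Ce^{-\sqrt\sigma/2}$. Since $\cN_\sigma\to\cN$ as $\sigma\to\infty$, (1) follows by summation.

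Any $\sigma\ge s$ exceeds $s^2$ after $O(n)$ doublings. So (1) and the first inequality in \eqref{eq:dyadic} give (2), and then (4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
It suffices to prove \eqref{eq:A} for smooth $S$. Indeed, it then holds for all $S$ because $U(\eta)$ is open. Moreover, Lemma \ref{lem:concave}(4) with $\chi=\chi[w_\Delta,\sigma(\eta')]$ then gives \eqref{eq:B} with any $\eta'<\min\{\eta,b\}$ in place of $\eta$. So let $S$ be smooth, and put
\[
 \chi^\circ:=\chi[w_\Delta,\sigma(2b)].
\]

\subsection*{The case of $q>r-p$}
Here $E\ne\bP^k$, and $q$ is at least the codimension $r-p+1$ of $\Lambda_E$ in $E$. Put
\[
 v:=\max\{\log\dist(y,\Lambda_E),-D-1\},\qquad\omega':=\omega+\ddc v\ge0.
\]
Where $v>-D-1$, the form $\omega'$ is pulled back from $\bP^{r-p}$ by the projection with center $\Lambda_E$. Thus $\omega'^q$ is supported in $\{\dist(y,\Lambda_E)\le e^{-D-1}\}$. By the support condition on $S$, we get $\chi^\circ S\wedge\omega'^q=0$. Therefore
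\[
 \int\chi^\circ S\wedge\omega^q=-\sum_{i<q}\int v\,\ddc\chi^\circ\wedge S\wedge\omega^i\wedge\omega'^{\,q-1-i}\le\frac{CD}{\sigma(2b)}.
\]
Lemma \ref{lem:mass} with $m=0$ gives $\cN(\chi^\circ S)\le CD^{-2b}$. This proves \eqref{eq:A} with $\eta=b$.

\subsection*{The case of $q\le r-p$}
Put $\epsilon:=b/(4k+16)$, and take $V$ and $L$ from Lemma \ref{lem:loj}. Set
\[
 m:=\lfloor\epsilon n/a\rfloor,\qquad h_i:=2^i\sigma(b/4),\qquad\sigma_i:=D^{(k+3)\epsilon}h_i.
\]
Then $d^{am}\le D^\epsilon$ and $\sigma_0=sD^{1-\epsilon}$. Let $I=O(n)$ be the first index with $h_I\ge s^2$.

We decompose $S$ according to the size of the weight $w$ in \eqref{eq:weight}. Let $\phi_{-1}:=1$, $\phi_I:=0$ and $\phi_i:=\chi[w,h_i]$ for $0\le i<I$. Put
\[
 \chi_i:=\chi[w_\Delta,h_0]\,(\phi_{i-1}-\phi_i)\qquad(0\le i\le I).
\]
These are $h_0$-cutoffs supported in $U(4b)$, and their sum equals $1$ on $U(b/4)$. On $\supp\chi_i$ we have $w\le h_i$ if $i<I$, and $w\ge h_i/4$ if $i>0$. We shall prove that
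\begin{align}
 \cN(\chi_iS)&\le\cN_{\sigma_i}(\chi_iS)+C(e^{-m/L}+D^{-b})&&(0\le i\le I),\label{eq:one}\\
 \cN_{\sigma_0}(\chi_0S)&\le CD^{-\epsilon},\label{eq:two}\\
 \cN_{\sigma_i}(\chi_iS)&\le CnD^{-b/2}&&(1\le i\le I).\label{eq:three}
\end{align}
Summing over $i$ then gives \eqref{eq:A} for a small $\eta>0$.

\smallskip\noindent{\em Proof of \eqref{eq:one}: discarding the branches near $V$.}
For $i=I$ this is Lemma \ref{lem:concave}(1). Let $i<I$ and $\beta:=\chi[w_V,4Lh_i]$. The function $(\chi_i\circ f^m)\beta$ is an $(h_0/d^m)$-cutoff. By Lemma \ref{lem:loj}(2), its mean over each fiber of $f^m$ is at most $Le^{-m/L}$. By Lemma \ref{lem:mass}, the part of $\cN(\chi_iS)$ carrying the factor $\beta\circ f^{n-m}$ is at most
\[
 Ce^{-m/L}+Cd^{(k+1)m}D^{b/4-4b}\le C(e^{-m/L}+D^{-b}).
\]
The remaining part is $G(0)$, where
\[
 G(t):=D^{q-r}\int\phi\,(f^n)^*\tau_{t\zeta}^*S\wedge N_q,\qquad
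 \phi:=(\chi_i\circ f^n)\,(1-\beta\circ f^{n-m}).
\]
We have $\|\phi N_q\|_{C^2}\le e^{Ch_i}$, since $h_i\ge s$.

Apply Lemma \ref{lem:sweep} to $W=e^{-C(m+1)}\Psi_m^*S$, with
\[
 j=n-m,\qquad\chi=1-\chi[w_V,8Lh_i],\qquad h=Ch_i,\qquad\alpha=D^{-\epsilon}/L.
\]
Its hypotheses hold by \eqref{eq:sweep} and Lemma \ref{lem:loj}(1). Since $\chi\circ f^{n-m}=1$ on $\supp\phi$, we obtain for $v\ge2$
\[
 \int_{\supp\phi\times\{|t|\le e^{-v}\}}\Psi_n^*S\wedge\tom^{q+1}\le\exp\bigl(Ch_i-D^{-(k+2)\epsilon}v/C\bigr).
\]
Now use Jensen's formula with $\gamma_{\sigma_i,\infty}$. It shows that $G(0)$ differs from the mean of $G$ on $\{|t|=e^{-\sigma_i}\}$ by at most
\[
 e^{Ch_i}\int_{\sigma_i}^\infty\exp\bigl(-D^{-(k+2)\epsilon}v/C\bigr)\,dv\le\exp(Ch_i-D^\epsilon h_i/C)\le1/D.
\]
On that circle, $\phi\le\chi_i\circ f^n\le\chi_i\circ\Psi_n+e^{Ch_i-\sigma_i}$. Averaging in $\zeta$ and using \eqref{eq:trivial}, we get $G(0)\le\cN_{\sigma_i}(\chi_iS)+C/D$.

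\smallskip\noindent{\em Proof of \eqref{eq:two}: the part far from the smaller exceptional subspaces.}
We bound the larger quantity $\cN_{\sigma_0}(S)$, which depends only on the pushforward of $S$ to $E$. By \eqref{eq:reg}, the choice of $A$ and Lemma \ref{lem:forms}(2),
\[
 \cN_0(S)\le C\int_E\omega_n^{r-q}\wedge N_q\le CD^{A-1}/s=C/D.
\]
The positive closed current $D^{q-r}(f^n)_*\Omega_{q+1}$ on $E$ has mass $C_0/D$. So Jensen's formula, \eqref{eq:Omega} and \eqref{eq:crofton} on $E$ give
\[
 \cN_{\sigma_0}(S)-\cN_0(S)\le\frac{D^{q-r}}s\,\bE\int\gamma_{0,\sigma_0}\Psi_n^*S\wedge\Omega_{q+1}\le\frac{C\sigma_0}{sD}=CD^{-\epsilon}.
\]

\smallskip\noindent{\em Proof of \eqref{eq:three}: projecting into a smaller exceptional subspace.}
Let $i\ge1$, and put $h:=h_i/C_1$ for a large constant $C_1$. By \eqref{eq:weight}, $\chi_i$ is at most the sum, over the exceptional $E'\subsetneq E$, of the functions
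\[
 \chi:=\chi[w_\Delta,h_0]\,\chi[w_{E'},h].
\]
Fix one $E'$. Choose $j$ with $D^{b/4}\le2^j<2D^{b/4}$, and put $\sigma:=2^{-j}\sigma_i$. Then
\[
 2\sigma(4b)\le\sigma\le D^{-\epsilon}h_i,\qquad3^j\le4D^{b/2}.
\]
By Lemma \ref{lem:concave}(3), it suffices to show that $\cN_\sigma(\chi S)\le CnD^{-b}$.

We have
\[
 \cN_\sigma(\chi S)=\int\chi S\wedge\hat N,\qquad
 \hat N:=D^{q-r}\,\bE(\tau_{e^{-\sigma}\zeta})_*(f^n)_*N_q.
\]
By \eqref{eq:reg}, $\hat N$ is a smooth positive form on $E$ with $\|\hat N\|_{C^1}\le e^{C\sigma}$. By continuity, the same formula holds for every current in $\cS(E,q)$ and every continuous function in place of $\chi$.

Take unitary coordinates $y=[y':y'']$ with $E'=\{y''=0\}$, and let $\pi(y):=[y':0]$. Consider the K\"ahler form
\[
 \omega'':=\tfrac12\ddc\log\bigl(|y'|^2+e^h|y''|^2\bigr),
\]
which is cohomologous to $\omega$. On $\supp\chi$ we have $|y''|\le Ce^{-h/2}|y'|$. There, in the affine charts given by a largest coordinate of $y'$, both $y''$ and $dy''$ have norm $O(e^{-h/2})$ with respect to $\omega''$, while $dy'$ has bounded norm. Hence
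\[
 \hat N-\pi^*\hat N\le Ce^{C\sigma-h/2}\,\omega''^{\,q}\quad\text{on }\supp\chi.
\]
Since $\sigma\le CD^{-\epsilon}h$ and $\int S\wedge\omega''^{\,q}\le1$, it follows that
\[
 \cN_\sigma(\chi S)\le\int\chi S\wedge\pi^*\hat N+1/D.
\]
If $q>\dim E'$, then $\pi^*\hat N=0$ and we are done.

Otherwise let $S':=(\mathrm{id}\times\pi)_*S$, defined by blowing up the center of $\pi$. Its mass is at most $1$, since off the center $\pi^*\omega$ is a limit of K\"ahler forms cohomologous to $\omega$. The coordinate $z$ is unchanged, so $S'\in\cS(E',q)$. For $(z,y)\in\supp\chi$ we have $w_\Delta(z,\pi y)\ge h_0/C\ge\sigma(2b)$, and so $\chi^\circ(z,\pi y)=1$. Regard $S'$ as an element of $\cS(E,q)$. Lemma \ref{lem:concave}(2) and \eqref{eq:A} for $E'$ give
\[
 \int\chi S\wedge\pi^*\hat N\le\cN_\sigma(\chi^\circ S')\le\cN(\chi^\circ S')+CnD^{-b}\le CnD^{-b}.
\]
This proves \eqref{eq:three}, and completes the proofs of Proposition \ref{prop:key} and Theorem \ref{th:decay}.
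\end{proof}

\end{document}
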